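\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1.05in]{geometry}
\usepackage{mathtools,amssymb,enumitem}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\N}{\mathbb N}
\newcommand{\W}{\mathcal W}
\newcommand{\Q}{\mathcal Q}
\newcommand{\WW}{\mathbb W}
\newcommand{\VV}{\mathbb V}
\newcommand{\M}{\mathcal M}
\newcommand{\fr}{*_{\mathrm r}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\DS}{\operatorname{DS}}
\newcommand{\KK}{\mathrm{KK}}
\newcommand{\au}{\approx_{\mathrm u}}
\newcommand{\sw}{\sim_{\mathrm w}}
\newcommand{\pw}{\prec_{\mathrm w}}
\newcommand{\eps}{\varepsilon}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
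\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.2em}

\title{Classification of stabilized exact $\mathrm C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $\W$ be the Razak--Jacelon algebra. It is shown that separable exact $\mathrm C^*$-algebras, simple or not and finite or not, are classified after tensoring with $\W\otimes\mathcal K$ by their homomorphisms into von Neumann algebras. With $\mathcal Z_0$ in place of $\W$, so that $\mathrm K$-theory is kept, they are classified by the same data together with a compatible $\KK$-equivalence. Neither nuclearity nor the UCT is assumed. As an application, the $\W$-stabilization of a simple exact reduced free product depends on a nuclear factor only through its von Neumann algebra and state.
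\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

In \cite{ELN}, Elliott, Li and Niu classify tracial reduced free products of nuclear UCT algebras by the Elliott invariant, once the algebra $D$ of an infinite free semicircular family has been adjoined. Their proof builds on \cite{HP,Sh} and on a classification of maps with nuclear source. They also exhibit two obstacles to a wider theory. Automorphisms of $D$ with the same $\mathrm K$-theoretic and tracial data need not be approximately unitarily equivalent. Inductive limits of their algebras with the same Elliott invariant need not be isomorphic. A von Neumann algebra detects the difference in both cases. We show that, for exact algebras and after a tensorial stabilization, von Neumann algebras and $\KK$-theory account for every obstruction to isomorphism.

Three stabilizations are familiar from the nuclear theory. Kirchberg classified nuclear algebras tensored with $\mathcal O_2$ by their ideal lattices; see \cite{Ga1}, and \cite{Ph,Ga2} for the refinement by $\KK$-theory. Tensoring with the Razak--Jacelon algebra $\W$ \cite{Ja} removes $\mathrm K$-theory but keeps ideals and traces. Tensoring with the monotracial stably projectionless algebra $\mathcal Z_0$ keeps $\mathrm K$-theory as well. For simple nuclear algebras these two cases are treated in \cite{EGLN,GL}. Robert proposed that the cone of traces classifies all nuclear $\W$-stabilizations, and we understand that OpenAI has announced a proof. Beyond nuclearity, Nawata \cite{Na} has shown that $\W\otimes\mathrm C^*_{\mathrm r}(\mathbb F_n)$ does not depend on $n\geq2$. We write
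\[
 \WW=\W\otimes\mathcal K,\qquad \VV=\mathcal Z_0\otimes\mathcal K .
\]

By Connes's theorem \cite{Co}, homomorphisms from a nuclear algebra into von Neumann algebras are governed by ranks, and this property characterizes nuclearity \cite{CGNN}. In general we keep the homomorphisms themselves, up to the following equivalence. For a $\mathrm C^*$-algebra $E$, let $\DS(E)$ be the set of \emph{doubly substochastic} maps
\[
 T(x)=\sum_{j=1}^n y_j^*xy_j,\qquad y_j\in E,\quad
 \sum_jy_j^*y_j\leq1,\quad\sum_jy_jy_j^*\leq1 .
\]
For maps $\phi,\psi:A\to E$, write $\psi\prec\phi$, and say that $\phi$ \emph{majorizes} $\psi$, if $\psi$ is a point-norm limit of maps $T\phi$ with $T\in\DS(E)$. Write $\phi\sim\psi$ if each majorizes the other. If $E$ is a von Neumann algebra, point-weak$^*$ limits define $\pw$ and $\sw$. Approximate unitary equivalence implies $\sw$, even when taken in the strong topology.

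Call a homomorphism $\alpha:A\to B^{**}$ \emph{continuous} if
\begin{equation}\label{eq:cont}
 \pi\alpha\sw\pi'\alpha
\end{equation}
whenever $\pi$ is a homomorphism from $B^{**}$ to a von Neumann algebra and $\pi'$ is the normal homomorphism agreeing with $\pi$ on $B$. For commutative $B$ this says that $\alpha(A)\subset B$. A \emph{bidual equivalence} is a pair of continuous homomorphisms $\alpha:A\to B^{**}$ and $\beta:B\to A^{**}$ with
\[
 \bar\beta\alpha\sw\id_A,\qquad\bar\alpha\beta\sw\id_B .
\]
The bar denotes the normal extension. All these conditions concern the weak topology of von Neumann algebras.

\begin{introtheorem}[Exact algebras: classification]\label{A}
Let $A$ and $B$ be separable exact $\mathrm C^*$-algebras. For every bidual equivalence $(\alpha,\beta)$ there is an isomorphism
\[
 \Phi:A\otimes\WW\longrightarrow B\otimes\WW
\]
with $\Phi\sim\alpha\otimes\id$ in $B^{**}\otimes\WW$. If $A\cong A\otimes\WW$ and $B\cong B\otimes\WW$, the following are equivalent.
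\begin{enumerate}
\item $A\cong B$.
\item $A$ and $B$ are bidual equivalent.
\item The functors $\M\mapsto\Hom(A,\M)/{\au}$ and $\M\mapsto\Hom(B,\M)/{\au}$ are naturally isomorphic on the category of von Neumann algebras with all $^*$-homomorphisms.
\end{enumerate}
\end{introtheorem}

Here $\au$ denotes approximate unitary equivalence. Theorem~\ref{A} follows from a classification of maps, in which the source is arbitrary and the maps need not be nuclear.

\begin{introtheorem}[Homomorphisms]\label{B}
Let $A$ and $B$ be separable, with $B$ exact.
\begin{enumerate}
\item Two homomorphisms $\phi,\psi:A\otimes\WW\to B\otimes\WW$ are approximately unitarily equivalent if and only if $\phi\sw\psi$ in $(B\otimes\WW)^{**}$.
\item For every continuous $\alpha:A\to B^{**}$ there is a homomorphism $\Phi:A\otimes\WW\to B\otimes\WW$ with $\Phi\sim\alpha\otimes\id$.
\end{enumerate}
\end{introtheorem}

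To retain $\mathrm K$-theory we use the group $\KK_\alpha(A,B)$ of Kasparov modules weakly contained in $\alpha$, defined in Section~\ref{sec:K}.

\begin{introtheorem}[Classification with $\mathrm K$-theory]\label{C}
Let $A$ and $B$ be separable and exact. If there are a bidual equivalence $(\alpha,\beta)$ and mutually inverse classes in $\KK_\alpha(A,B)$ and $\KK_\beta(B,A)$, then
\[
 A\otimes\VV\cong B\otimes\VV .
\]
Thus, for algebras absorbing $\VV$, the existence of these data is equivalent to isomorphism.
\end{introtheorem}

The invariant is much larger than the Elliott invariant, and Example~\ref{ex:sharp} shows that it has to be. It can nevertheless be compared directly. For reduced free products this gives the following result, in which the states need not be traces.

\begin{introtheorem}[Reduced free products]\label{D}
Let $M$ be a von Neumann algebra with a faithful normal state, and let $A_1,A_2\subset M$ be weakly dense unital separable nuclear $\mathrm C^*$-subalgebras. Let $P\neq\C$ be unital, separable and exact, with a faithful state. If $A_1\fr P$ and $A_2\fr P$ are simple, they are bidual equivalent, and hence
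\[
 (A_1\fr P)\otimes\WW\cong(A_2\fr P)\otimes\WW .
\]
\end{introtheorem}

For $\mathrm C(\mathbb T)\subset\mathrm C([0,1])$ and $P=\mathrm C^*_{\mathrm r}(\mathbb F_n)$ this is the stable form of \cite[Theorem~A]{Na}. All our conclusions concern stabilizations; the unstabilized theorem of \cite{ELN} is not reproved.

Majorization is a convex condition, so it descends from $B^{**}$ to $B$. This use of convexity follows Kirchberg and R{\o}rdam \cite{KR}, and doubly stochastic intertwiners go back to Haagerup \cite{Ha1}. We turn a doubly substochastic family into a single intertwiner by means of a circular system, as Haagerup and Thorbj{\o}rnsen do for projections \cite{HT1}; see also \cite{Ha2}. This step takes place in $B\otimes D$, and it is the only use of exactness in Theorems~\ref{A}--\ref{C}. The $2\times2$ matrix argument and the descent from sequence algebras follow \cite{Ga1}. The proof of Theorem~\ref{D} extends the endpoint arguments of \cite[Section~6]{ELN} and \cite[Section~4]{Na}.

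Section~\ref{sec:prelim} collects preliminaries, and Section~\ref{sec:unique} proves uniqueness. Existence and Theorem~\ref{A} are proved in Section~\ref{sec:exist}, and Theorem~\ref{C} in Section~\ref{sec:K}. Section~\ref{sec:ex} contains examples and the proof of Theorem~\ref{D}.

\section{Preliminaries}\label{sec:prelim}

Tensor products are minimal unless indicated, and $\Q$ is the universal UHF algebra. If $E$ is separable and $\Q$-stable, there are isomorphisms $E\otimes\Q\to E$ whose restrictions to $E\otimes1$ tend to the identity. For nuclear $C$ we regard $B^{**}\otimes C$ as a subalgebra of $(B\otimes C)^{**}$. Direct sums of maps into a stable algebra are Cuntz sums, and $1_m\in\mathrm M_n$ is the sum of the first $m$ diagonal matrix units. Standard facts on exactness and local reflexivity are in \cite{BO}.

\subsection{Majorization}

The set $\DS(E)$ is convex, is closed under composition, and consists of complete contractions. Put $f(t)=\min(1,t^{-1/2})$. The substitution
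\begin{equation}\label{eq:norm}
 y_j\longmapsto f\Big(\sum_iy_iy_i^*\Big)\,y_j\,f\Big(\sum_iy_i^*y_i\Big)
\end{equation}
makes any finite family doubly substochastic, and fixes those that already are.

\begin{lemma}\label{lem:HB}
Let $G$ be a finite set and $\phi,\psi:G\to E$. The set $\{T\phi:T\in\DS(E)\}$ is weak$^*$ dense in $\{T\phi:T\in\DS(E^{**})\}$, and $\psi$ has the same distance from the first set as from its weak$^*$ closure. In particular, for maps into $E$, the relation $\pw$ in $E^{**}$ coincides with $\prec$ in $E$.
\end{lemma}
\begin{proof}
Density follows from Kaplansky's theorem and \eqref{eq:norm}. The statement about distances holds for any convex set, by the Hahn--Banach theorem.
\end{proof}

In particular, multipliers may be used as coefficients $y_j$.

\subsection{Sequence algebras}

Put $E_\infty=\ell^\infty(E)/c_0(E)$. Let $\phi,\psi:A\to E_\infty$ have representing sequences $(\phi_n)$ and $(\psi_n)$. Write $\psi\prec_\infty\phi$ if, for each finite $G\subset A$,
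\[
 \inf_{T\in\DS(E)}\ \max_{a\in G}\|\psi_n(a)-T\phi_n(a)\|\longrightarrow0,
\]
and define $\sim_\infty$ accordingly. The number of coefficients may grow with $n$. By \eqref{eq:norm}, doubly substochastic families lift, so $\prec$ in $E_\infty$ implies $\prec_\infty$.

We use diagonal sequence arguments freely, along with two facts from \cite[Sections~3 and~4]{Ga1}. In both, $A$ is separable, $\phi,\psi:A\to E_\infty$ are homomorphisms, and unitaries are taken in $\mathrm M(E)_\infty$.
\begin{enumerate}[label=\textup{(S\arabic*)}]
\item If $E$ is stable and a contraction $v$ satisfies $v\phi v^*=\psi$ and $v^*\psi v=\phi$, then $\phi$ and $\psi$ are unitarily equivalent.
\item If $\phi$ is unitarily equivalent to $(\phi_{\eta(n)})_n$ whenever $\eta(n)\to\infty$, then $\phi$ is unitarily equivalent to a homomorphism $A\to E$.
\end{enumerate}

\subsection{The algebra $\W$}

The algebra $\W$ is simple, nuclear, monotracial and $\Q$-stable. It has stable rank one and $\mathrm K_*(\W)=0$. By Robert's theorem \cite{Ro}, nonzero homomorphisms from $\W$, $\WW$ or $\VV$ into $\WW$ or $\VV$ are determined up to $\au$ by their $\mathrm K_0$-map and the factor by which they scale the trace. All values of these data occur. There is a continuous action $(\sigma_t)_{t>0}$ of the positive reals on $\WW$ in which $\sigma_t$ scales the trace by $t$ \cite{KiKu,Ro}.

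\begin{lemma}\label{lem:W}
There are unitaries $u_N\in\mathrm M_{N+1}(\W)^\sim$, connected to $1$, such that
\[
 \|u_N(1_N\otimes w)u_N^*-1_{N+1}\otimes w\|\longrightarrow0\qquad(w\in\W).
\]
\end{lemma}
\begin{proof}
Let $\iota:\W\to\WW$ be the corner embedding. Then $\sigma_N\iota\au\iota^{\oplus N}$, and
\[
 \|\sigma_{N+1}\iota(w)-\sigma_N\iota(w)\|=\|\sigma_{1+1/N}\iota(w)-\iota(w)\|\longrightarrow0 .
\]
So the assertion holds with unitaries of $\mathrm M(\WW)$. Cutting these down gives contractions $v_N\in\mathrm M_{N+1}(\W)$ with the same property and with $(1-|v_N|)(1_N\otimes w)\to0$. By stable rank one, $v_N$ is within $1/N$ of $u_N|v_N|$ for a unitary $u_N$. The unitary group is connected because $\mathrm K_1(\W)=0$.
\end{proof}

\section{Comparison and uniqueness}\label{sec:unique}

\subsection{Comparison in relative commutants}

For a completely positive contraction $\chi:A\to B_\infty$, put
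\[
 R(\chi)=\{x\in B_\infty\cap\chi(A)':x\chi(ab)=x\chi(a)\chi(b)\text{ for all }a,b\in A\}.
\]
Let $F(\chi)$ be the quotient of this $\mathrm C^*$-algebra by the annihilator of $\chi(A)$. Then $a\otimes x\mapsto x\chi(a)$ defines a homomorphism $A\otimes_{\max}F(\chi)\to B_\infty$.

\begin{proposition}\label{prop:comp}
Let $A$ be separable and let $B$ be separable, exact and $\Q$-stable. Let $k,l,e\in F(\chi)$ be positive contractions with $le=e$ and $l\chi\prec_\infty k\chi$. Then
\[
 m[e]\leq(m+1)[k]\qquad(m\geq1)
\]
in the Cuntz semigroup of $F(\chi)$.
\end{proposition}
\begin{proof}
Lift $k,l,e$ to positive contractions in $R(\chi)$. Choose a sequence of doubly substochastic families $(y_{n,j})_j$ in $B$ which carries $k\chi$ to $l\chi$. Replace $B,\chi,k$ by their tensor products with $\mathrm M_{m+1}$ or its unit, and replace $l,e$ by $l\otimes1_m$, $e\otimes1_m$. Use the families
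\[
 (m+1)^{-1/2}\,y_{n,j}\otimes e_{pq}\qquad(p\leq m+1,\ q\leq m).
\]
In this way we may assume that $\sum_jy_{n,j}y_{n,j}^*\leq t<1$, and it remains to prove $e\precsim k$.

Let $\ell_0,\ell_1,\ldots$ be the isometries generating $\mathcal O_\infty$. The circular elements $c_i=\ell_{2i}+\ell_{2i+1}^*$ generate a unital copy of $D$, with faithful trace $\tau$. Put $\E=\id\otimes\tau:B\otimes D\to B$. Choose an orthonormal basis $(\xi_i)$ of $L^2(D,\tau)$ whose span is a norm-dense subspace of $D$. For a finite sum $z=\sum_iz_i\otimes\xi_i$ with $z_i\in B$, put
\[
 L(z)=\sum_iz_i\otimes\ell_{2i},\qquad L'(z)=\sum_iz_i\otimes\ell_{2i+1}^*,\qquad\Lambda(z)=L(z)+L'(z).
\]
Then $\Lambda(z)\in B\otimes D$ and
\begin{equation}\label{eq:L}
 L(z)^*L(z)=\E(z^*z),\qquad L'(z)L'(z)^*=\E(zz^*).
\end{equation}
So $L$, $L'$ and $\Lambda$ extend to bounded $B$-bimodule maps on $B\otimes D$. We apply them, and $\E$, coordinatewise on $(B\otimes D)_\infty$.

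Let $y=(\sum_jy_{n,j}\otimes c_j)_n$. By \eqref{eq:L}, $\|y\|\leq2$. Moreover,
\[
 \E(y^*k\chi(a)y)=l\chi(a),\qquad\E(y^*y)\leq1,\qquad\E(yy^*)\leq t .
\]
Put $y_1=k^{1/2}ye^{1/2}$ and $d_a=[\chi(a),y_1]$. Then $\E(y_1^*\chi(a)y_1)=e\chi(a)$ and $\E(y_1^*y_1)\leq e$. Since $k,e\in R(\chi)$, expanding $d_a^*d_a$ gives
\begin{equation}\label{eq:d}
 0\leq\E(d_a^*d_a)=\chi(a)^*\big(\E(y_1^*y_1)-e\big)\chi(a)\leq0 .
\end{equation}

We now remove the errors $d_a$. The $\mathrm C^*$-algebra
\[
 J=\{x\in(B\otimes D)_\infty:\E(x^*x)=\E(xx^*)=0\}
\]
is a $B_\infty$-bimodule and contains every $d_a^*d_a$. A quasicentral approximate unit of $J$ and a diagonal argument give a positive contraction $r\in J$ which commutes with $e$ and $\chi(A)$ and satisfies $d_ar=d_a$ for all $a$. Put $z=k^{1/2}y(1-r)$. Then $ze^{1/2}=y_1(1-r)$ commutes with $\chi(A)$. By bimodularity, so does
\[
 x=\Lambda(z)e^{1/2}=k^{1/2}\Lambda(y(1-r))e^{1/2}.
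\]

We have $\E(zz^*)\leq t$. Since $r\in J$, the Cauchy--Schwarz inequality gives $e^{1/2}\E(z^*z)e^{1/2}=\E(y_1^*y_1)$. Represent $(B\otimes\mathcal O_\infty)_\infty$ faithfully, and let $\zeta$ be a vector in the range of some $\chi(a)$. By \eqref{eq:L} and \eqref{eq:d},
\[
 \|x\zeta\|\geq\|L(z)e^{1/2}\zeta\|-\|L'(z)e^{1/2}\zeta\|\geq(1-\sqrt t)\,\|e^{1/2}\zeta\| .
\]
Thus, for all $a\in A$,
\begin{equation}\label{eq:x}
 \chi(a)^*\big(x^*x-(1-\sqrt t)^2e\big)\chi(a)\geq0,\qquad xx^*\leq4k .
\end{equation}

It remains to return to $B_\infty$. By \cite{HT2}, $D$ embeds unitally in $\Q_\infty$. Exactness of $B$ gives $B\otimes\Q_\infty\subset(B\otimes\Q)_\infty$. Hence $\Q$-stability gives a homomorphism $B\otimes D\to B_\infty$ which is the identity on $B$. A diagonal argument yields a homomorphism
\[
 \mathrm C^*(x,k,e,\chi(A))\longrightarrow B_\infty
\]
fixing $k$, $e$ and $\chi(A)$. The image of $x$ belongs to $R(\chi)$ and satisfies \eqref{eq:x}. In $F(\chi)$ we obtain $e\precsim x^*x$ and $xx^*\precsim k$.
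\end{proof}

\subsection{Uniqueness}

\begin{theorem}\label{thm:unique}
Let $A$ be separable and let $B$ be separable, exact, stable and $\Q$-stable. If $\phi,\psi:A\otimes\W\to B_\infty$ are homomorphisms with $\phi\sim_\infty\psi$, then they are unitarily equivalent.
\end{theorem}
\begin{proof}
Fix a finite set $G\subset A\otimes\W$ and $\eps>0$. Call two homomorphisms $\lambda,\mu$ into matrix algebras over $B_\infty$ \emph{$\eps$-equivalent} if, for some rectangular contraction $v$, both $v\lambda v^*-\mu$ and $v^*\mu v-\lambda$ are smaller than $\eps$ on $G$. By Lemma~\ref{lem:W}, there is $N$ such that $\lambda^{\oplus N}$ and $\lambda^{\oplus(N+1)}$ are $\eps$-equivalent for \emph{every} $\lambda$.

Put $\chi=\phi\oplus\psi$, with values in $\mathrm M_2(B)_\infty$. Each projection $f$ over $F(\chi)$ gives a homomorphism $f\chi$. By the choice of $N$, for projections $f,r$,
\begin{equation}\label{eq:small}
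 N[r]\leq[f]\quad\Longrightarrow\quad(f\oplus r)\chi\text{ and }f\chi\text{ are $\eps$-equivalent}.
\end{equation}
Let $p,q\in F(\chi)$ be the projections with $p\chi=\phi\oplus0$ and $q\chi=0\oplus\psi$, and put $n=3N$. Two applications of Proposition~\ref{prop:comp} give a projection $r$ such that, in the Murray--von Neumann semigroup,
\[
 n[p]+[r]=(n+1)[q]\leq(n+2)[p].
\]
By induction, $n[p]+j[r]\leq(n+2j)[p]$. Thus $n[r]\leq3n[p]$, and so $Nn[r]\leq n^2[p]$. For $m=n(n+1)$ we have
\[
 m[q]=n^2[p]+n[r],\qquad m[p]=n^2[p]+n[p].
\]
By \eqref{eq:small}, both $\phi^{\oplus m}$ and $\psi^{\oplus m}$ are $\eps$-equivalent to $\phi^{\oplus n^2}$.

For separable $C\subset B_\infty$, $\Q$-stability gives a homomorphism $\mathrm M_m(C)\to B_\infty$ with $1_m\otimes c\mapsto c$. Hence $\phi$ and $\psi$ are $2\eps$-equivalent. As $G$ and $\eps$ are arbitrary, a diagonal argument and (S1) finish the proof.
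\end{proof}

Together with Lemma~\ref{lem:HB}, this proves Theorem~\ref{B}(i).

\section{Existence and classification}\label{sec:exist}

\subsection{Outline of the existence argument}

Let $A$ and $B$ be separable, with $B$ exact, and let $\alpha:A\to B^{**}$ be continuous. We use the Razak blocks
\[
 Z_N=\mathrm C_0((0,1),\mathrm M_{N+1})+\C z,\qquad z(t)=\diag(1,\ldots,1,t).
\]
\begin{enumerate}
\item \emph{An order zero approximation.} Continuity gives an order zero map into $(B\otimes\Q)_\infty$ all of whose cutoffs are equivalent to $\alpha$.
\item \emph{Copying the boundary.} The part on which such a map fails to be multiplicative can be copied $N$ times into the part on which it is multiplicative. This gives a homomorphism on $A\otimes Z_N$.
\item \emph{Absorbing the boundary.} After tensoring with $\W$, the passage from $N$ to $N+1$ copies is approximately a unitary conjugation. This gives approximate homomorphisms on $A\otimes\W$, which descend by uniqueness.
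\end{enumerate}
Relations involving $\alpha\otimes1$ are computed over $B^{**}\otimes\Q$. By Lemma~\ref{lem:HB}, any resulting relation between maps into $(B\otimes\Q)_\infty$ already holds over $B\otimes\Q$.

\subsection{Realization of continuous homomorphisms}

Let $\mathcal H$ be the set of continuous $h:[0,1]\to[0,1]$ with $h(0)=0$ and $h=1$ near $1$.

\begin{lemma}\label{lem:oz}
There are a completely positive contraction $\chi:A\to(B\otimes\Q)_\infty$ and a positive contraction $k\in F(\chi)$ such that $h(k)\chi\sim_\infty\alpha\otimes1$ for all $h\in\mathcal H$.
\end{lemma}
\begin{proof}
Apply \eqref{eq:cont} to the canonical inclusion $\pi$ of $B^{**}$ in its own bidual. Since $\pi'\alpha\pw\pi\alpha$, Lemma~\ref{lem:HB} gives a net $T_\lambda\in\DS(B^{**})$ with $\pi T_\lambda\alpha\to\pi'\alpha$ point-weak$^*$. By Kaplansky's theorem, choose $b_\lambda(a)\in B$ of norm at most $\|a\|$ with $b_\lambda(a)\to\alpha(a)$ in the $\sigma$-strong$^*$ topology. We may use one index set for both nets. Then
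\[
 \pi b_\lambda(a)=\pi'b_\lambda(a)\longrightarrow\pi'\alpha(a).
\]
Hence $b_\lambda(a)-T_\lambda\alpha(a)\to0$ weakly in the Banach space $B^{**}$. After passing to convex combinations of tails, this convergence holds in norm.

Fix a finite set $G\subset A$ and $\eps>0$. Pass to a tail on which $\|b_\lambda(a)-T_\lambda\alpha(a)\|<\eps$ for $a\in G$. The bounded $\sigma$-strong$^*$ null nets in $B$ form an ideal in the $\mathrm C^*$-algebra of bounded convergent nets. This ideal contains the defects of $(b_\lambda)$ from being linear, multiplicative and $^*$-preserving. A quasicentral approximate unit therefore gives positive contractions $k_\lambda\in1+B$ such that:
\begin{itemize}
\item $k_\lambda\to1$ strongly;
\item uniformly in $\lambda$, $k_\lambda$ commutes with $b_\lambda(G)$ within $\eps$ and annihilates any prescribed finitely many defects within $\eps$.
\end{itemize}
Let $f:[0,1]\to[0,1]$ be continuous and supported in $[1-\eps,1]$, with $f(1)=1$. Put $c_\lambda=f(k_\lambda)b_\lambda f(k_\lambda)$. Again $\pi c_\lambda\to\pi'\alpha$ point-weak$^*$.

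Now use $\pi\alpha\pw\pi'\alpha$. By Lemma~\ref{lem:HB}, $\alpha|_G$ lies in the weak closure of the set of all $Tc_\lambda|_G$ with $T\in\DS(B^{**})$. So, for suitable $\lambda_i$ and $S_i\in\DS(B^{**})$,
\[
 \Big\|\alpha(a)-\frac1m\sum_{i=1}^mS_ic_{\lambda_i}(a)\Big\|<\eps\qquad(a\in G).
\]
Put $b=\diag(b_{\lambda_i})$ and $k=\diag(k_{\lambda_i})$, using a unital inclusion $\mathrm M_m\subset\Q$. The normalized partial trace over $\mathrm M_m$ is doubly substochastic. Thus, within $\eps$ on $G$,
\begin{equation}\label{eq:sandwich}
 b\prec\alpha\otimes1\prec f(k)\,b\,f(k).
\end{equation}

Let $\eps\to0$ while the finite sets exhaust a countable dense $\mathbb Q[i]$-$^*$-subalgebra of $A$ and its defects. Denote the resulting elements of the sequence algebra by $b$ and $k'$. Then $k'$ commutes with the range of $b$, and $b$ is a contractive $^*$-homomorphism on the support of $k'$. So $\chi=\min(2k',1)b$ extends to a completely positive contraction on $A$. Let $k\in F(\chi)$ be given by $(2k'-1)_+$, multiplied by a local unit. For $h\in\mathcal H$, the map $h(k)\chi$ has the form $g(k')\,b\,g(k')$ with $g=1$ near $1$. Since $gf=f$ at all late stages, \eqref{eq:sandwich} proves the lemma.
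\end{proof}

\begin{lemma}\label{lem:razak}
For each $N$ there is a homomorphism $\Pi_N:A\otimes Z_N\to(B\otimes\Q)_\infty$ with $\Pi_N(\,\cdot\otimes z)\sim_\infty\alpha\otimes1$.
\end{lemma}
\begin{proof}
Take $\chi,k$ from Lemma~\ref{lem:oz}, and put $F=F(\chi)$. Choose $h_1,\ldots,h_{N+1}\in\mathcal H$ which rise from $0$ to $1$ on disjoint subintervals of $[1/4,1/2]$ and are locally constant elsewhere. Put
\[
 \hat k=\diag(h_1(k),\ldots,h_{N+1}(k)).
\]
The row $w$ with entries $(h_j-h_j^2)^{1/2}(k)$ satisfies $w^*w=\hat k-\hat k^2$, since its entries are mutually orthogonal.

Choose $e,l,k_0$ of the form $h(k)$, $h\in\mathcal H$, as follows. The function defining $e$ is $1$ on $[1/4,1]$, that defining $k_0$ vanishes on $[0,1/2]$, and $le=e$. Then $l\chi\sim_\infty k_0\chi$, so $N[e]\leq(N+1)[k_0]$ by Proposition~\ref{prop:comp}. Hence there are columns $s_1,\ldots,s_N$ of length $N+1$, with entries in $\overline{k_0F}$, such that $s_i^*s_j=\delta_{ij}(2e-1)_+$. The elements $x_i=s_iw\in\mathrm M_{N+1}(F)$ satisfy
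\[
 x_i^*x_j=\delta_{ij}(\hat k-\hat k^2),\qquad\hat kx_i=x_i .
\]
Let $v_i$ be the polar part of $x_i$ and put $v_{N+1}=1_{(0,1)}(\hat k)$. These partial isometries have a common initial projection and orthogonal ranges. The formulas
\[
 f\otimes e_{ij}\longmapsto v_if(\hat k)v_j^*\quad(f\in\mathrm C_0(0,1)),\qquad z\longmapsto\hat k
\]
define a homomorphism $Z_N\to\mathrm M_{N+1}(F)$. Multiply it by $\chi$ and identify $\Q\otimes\mathrm M_{N+1}$ with $\Q$. Every diagonal entry of $\hat k\chi$ is equivalent to $\alpha\otimes1$, which gives the assertion.
\end{proof}

\begin{lemma}\label{lem:gamma}
There are $^*$-preserving linear maps $\Gamma_N:\W\to Z_N\otimes\W$, asymptotically multiplicative and asymptotically contractive, with the following property. On each finite subset of $\W$, the maps $\Gamma_N$ and $w\mapsto z\otimes w$ majorize each other up to errors tending to zero.
\end{lemma}
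\begin{proof}
Let $u(t)$ be a unitary path from $1$ to the unitary $u_N$ of Lemma~\ref{lem:W}. Put
\[
 \Gamma_N(w)(t)=u(t)(1_N\otimes w)u(t)^*+t\big(1_{N+1}\otimes w-u_N(1_N\otimes w)u_N^*\big).
\]
The endpoint values show that $\Gamma_N(w)\in Z_N\otimes\W$. The first term is a homomorphism and the second tends to zero.

By Lemma~\ref{lem:HB}, majorization can be checked in
\[
 (Z_N\otimes\W)^{**}=\mathrm C_0((0,1),\mathrm M_{N+1}(\W))^{**}\oplus\W^{**}.
\]
In the second summand both maps send $w$ to $w$. In the first, $\Gamma_N$ is unitarily equivalent to $w\mapsto1_N\otimes w$ up to a small error, and this map is a compression of $w\mapsto z\otimes w$. Conversely, average $1_N\otimes w$ over the cyclic permutations and compress by $z^{1/2}$. The result is $\frac N{N+1}z\otimes w$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}\textup{(ii)}]
Consider the maps $(\Pi_N\otimes\id_\W)(\id_A\otimes\Gamma_N)$ on the algebraic tensor product of $A$ and $\W$, and take a sufficiently late coordinate of each. By Lemmas~\ref{lem:razak} and~\ref{lem:gamma}, this gives a homomorphism
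\[
 \phi:A\otimes\W\longrightarrow(B\otimes\Q\otimes\W)_\infty,\qquad\phi\sim_\infty\alpha\otimes1\otimes\id .
\]
Tensor with $\mathcal K$. The map on the right is constant, so every reparameterization $\psi$ of $\phi$ satisfies the same relation. By Lemma~\ref{lem:HB}, $\psi\sim_\infty\phi$ over $B\otimes\Q\otimes\WW$. Theorem~\ref{thm:unique} and (S2) give a homomorphism $A\otimes\WW\to B\otimes\Q\otimes\WW$ equivalent to $\alpha\otimes1\otimes\id$. Finally, compose with an isomorphism $\Q\otimes\WW\to\WW$ whose restriction to $1\otimes\WW$ is approximately inner.
\end{proof}

\subsection{Completion of the classification}

\begin{proof}[Proof of Theorem~\ref{A}]
Choose $\Phi\sim\alpha\otimes\id$ and $\Psi\sim\beta\otimes\id$ by Theorem~\ref{B}(ii). The relation $\sim$ is preserved by composition with homomorphisms on either side. Hence
\begin{equation}\label{eq:inverse}
 \Psi\Phi\sim(\beta\otimes\id)\Phi\sim\bar\beta\alpha\otimes\id\sw\id
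\end{equation}
in $(A\otimes\WW)^{**}$. By Theorem~\ref{B}(i), $\Psi\Phi\au\id$, and likewise $\Phi\Psi\au\id$. Elliott's intertwining argument gives an isomorphism approximately unitarily equivalent to $\Phi$. This proves the first assertion and (ii)$\Rightarrow$(i).

The implication (i)$\Rightarrow$(iii) is clear. Assume (iii). Let $\alpha:A\to B^{**}$ correspond to the inclusion of $B$, and let $\beta:B\to A^{**}$ correspond to the inclusion of $A$. Since $\pi$ and $\pi'$ agree on $B$, naturality gives $\pi\alpha\au\pi'\alpha$. Naturality under $\bar\beta$ gives $\bar\beta\alpha\au\id_A$. By symmetry, $(\alpha,\beta)$ is a bidual equivalence.
\end{proof}

For inclusions, continuity can be automatic.

\begin{corollary}
Let $A\subset B$ be separable and exact. Suppose that every homomorphism from $A$ to a von Neumann algebra extends to $B$, uniquely up to $\sw$. Then $A\otimes\WW\cong B\otimes\WW$.
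\end{corollary}
\begin{proof}
Let $\alpha$ be the inclusion and let $\beta:B\to A^{**}$ extend $\id_A$. The maps $\pi\beta$ and $\pi'\beta$ agree on $A$, as do $\bar\alpha\beta$ and $\id_B$. So $(\alpha,\beta)$ is a bidual equivalence.
\end{proof}

\section{Classification with $\mathrm K$-theory}\label{sec:K}

\subsection{Subordinate Kasparov groups}

Let $\alpha:A\to B^{**}$ be a homomorphism. A representation $\rho$ of $A$ on a countably generated Hilbert $B$-module is \emph{subordinate} to $\alpha$ if every map $a\mapsto[\langle\xi_i,\rho(a)\xi_j\rangle]\in\mathrm M_n(B)$ is a point-weak$^*$ limit of finite sums $\sum_ly_l^*\alpha(\cdot)y_l$, with $y_l\in\mathrm M_{1,n}(B^{**})$. This depends only on the $\sw$-class of $\alpha$. If $\alpha(A)\subset B$, convexity allows point-norm limits with coefficients over $B$.

Let $\KK_\alpha(A,B)$ be the group of homotopy classes of pairs $(\rho_+,\rho_-)$ of subordinate representations on one module, with $\rho_+-\rho_-$ compact-valued. Homotopies, and more generally pairs over $\mathrm C(\Omega,B)$, are required to be subordinate to the constant map $\alpha$. If $\alpha(A)\subset B$, a partition of unity shows that this can be checked fibrewise.

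This is Kirchberg's $\KK$-theory relative to an operator convex cone, modelled on \cite{Sk}; see \cite[Sections~11--12]{Ga2}. The usual constructions of $\KK$-theory change representations only by direct sums, restrictions to submodules and tensor products. These operations preserve subordination. Thus the usual identities hold, and there is an associative product
\[
 \KK_\alpha(A,B)\times\KK_\beta(B,C)\longrightarrow\KK_{\bar\beta\alpha}(A,C),
\]
which we write as composition. A subordinate homomorphism $\phi$ has the class $[\phi]=[\phi,0]$.

Put $\overline\N=\N\cup\{\infty\}$. Following Pimsner's description of convergence in $\KK$ (see \cite{Da2}), write $\kappa\rightsquigarrow\kappa'$ if some subordinate class over $\mathrm C(\overline\N,B)$ equals $\kappa$ at every $n\in\N$ and $\kappa'$ at $\infty$. This relation is preserved by products with a fixed class.

For $m\in\mathbb Z$ and $t>0$, let $\gamma_{m,t}$ be an endomorphism of $\VV$ which multiplies $\mathrm K_0(\VV)=\mathbb Z$ by $m$ and the trace by $t$. We take $\gamma_{1,1}=\id$ and $\gamma_{0,t}=j\sigma_ti$, where $i:\VV\to\WW$ and $j:\WW\to\VV$ are fixed trace-preserving homomorphisms. For a completely positive map $\chi$, write $\chi_{m,t}=\chi\otimes\gamma_{m,t}$. Robert's theorem gives
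\begin{equation}\label{eq:add}
 \chi_{m,t}\oplus\chi_{m',t'}\au\chi_{m+m',t+t'} .
\end{equation}
In particular $\gamma_{0,1-t}\prec\id\prec\gamma_{0,1+t}$ for $0<t<1$, so $\gamma_{0,1}\sim\id$.

Since $\VV$ is simple and nuclear, all Kasparov $\VV$--$\VV$ modules and their homotopies are subordinate to the identity \cite[Theorem~3.3]{Ga1}. So exterior products with $\KK(\VV,\VV)=\mathbb Z$ are defined, and $\kappa\otimes[\gamma_{m,t}]=m(\kappa\otimes1)$.

\subsection{Standard pairs}

Let $A$ and $B$ be separable, with $B$ exact and stable, and let $\theta:A\to B$ be a homomorphism. Replacing $\theta$ by $\theta\oplus0$, we may assume $\theta(A)r=0$ for an isometry $r\in\mathrm M(B)$. Let $\Theta=\theta\oplus\theta\oplus\cdots$ act on $\ell^2(B)$.

A contractive coefficient map of a subordinate representation is a limit of maps $Y^*\theta^{\oplus m}Y$ with $\|Y\|\leq1$. To obtain the norm bound, multiply $Y$ by the image of an approximate unit of $A$ and rescale. The next lemma is Kasparov's absorption argument \cite{Ka}.

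\begin{lemma}\label{lem:absorb}
If $\rho$ is subordinate to $\theta$, then $\rho\oplus\Theta$ is unitarily equivalent to $\Theta$ modulo compact operators.
\end{lemma}
\begin{proof}
Let $\rho'$ be the infinite repeat of $\rho\oplus0$, regarded as acting on the module $B$. Choose $d_n\in B_+$ with $\sum d_n^2=1$ and $\sum\|[d_n,\rho'(a)]\|<\infty$ for $a$ in a countable dense set. Adjoining the entry $r(1-Y^*Y)^{1/2}$ makes a contractive column $Y$ an isometry without changing $Y^*\Theta Y$. So there are isometries $w_n:B\to\ell^2(B)$, with values in disjoint blocks of coordinates, such that
\[
 \sum_n\|d_n(w_n^*\Theta(a)w_n-\rho'(a))d_n\|<\infty
\]
on the same dense set. For the isometry $V=\sum w_nd_n$, the map $V^*\Theta V-\rho'$ is compact-valued. Hence $V$ intertwines $\rho'$ and $\Theta$ modulo compacts. Apply the equivalence $\rho\oplus\rho'\cong\rho'$ on the range of $V$, and the identity on its complement.
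\end{proof}

Thus every class in $\KK_\theta(A,B)$ is represented by a \emph{standard pair}, that is, a subordinate pair on $\ell^2(B)$ with both $\rho_\pm-\Theta$ compact-valued.

\begin{proposition}\label{prop:E}
To each $\kappa\in\KK_\theta(A,B)$ one can assign a homomorphism $\mathcal E(\kappa):A\otimes\VV\to B\otimes\VV$, defined up to $\au$, such that:
\begin{enumerate}
\item $\mathcal E(\kappa)\sim\theta\otimes\id$;
\item $\mathcal E([\phi])\au\phi\otimes\id$ for every homomorphism $\phi\sim\theta$;
\item $\kappa\otimes1\rightsquigarrow[\mathcal E(\kappa)]$;
\item if $\kappa\rightsquigarrow\kappa'$, then $\mathcal E(\kappa)\au\mathcal E(\kappa')$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Negligible summands.} Call a sequence of completely positive contractions $\nu_n:A\otimes\WW\to B\otimes\WW$ \emph{negligible} if it is asymptotically multiplicative and $(\nu_n)\prec_\infty(\theta\otimes\sigma_{s_n})$ for some $s_n\to0$. Use the same word for its composite with $i$ and $j$. Continuity of $\sigma$ gives
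\[
 (\nu_n\oplus(\theta\otimes\id))_n\sim_\infty\theta\otimes\id .
\]
By Theorem~\ref{thm:unique} and (S1), adding a negligible sequence to $\theta_{0,1}$ does not change its unitary class in the sequence algebra.

Let $\chi_n:A\to B$ be asymptotically multiplicative contractive coefficient maps of subordinate representations. Fix a dense sequence in $A$. On its first $n$ terms, $\chi_n$ is within $1/n$ of a compression of $\theta^{\oplus m_n}$, for some $m_n\geq n$. Call a positive sequence $(t_n)$ \emph{small} for $(\chi_n)$ if $m_nt_n\to0$. In that case $((\chi_n)_{0,t_n})_n$ is negligible.

\emph{Construction.} Let $(\rho_+,\rho_-)$ be a standard pair, and let $\chi_n^\pm$ be the compressions of $\rho_\pm$ to the first $n$ coordinates. They are asymptotically multiplicative. For $(t_n)$ small for both, put
\[
 \phi_n=(\chi_n^+)_{1,t_n}\oplus(\chi_n^-)_{-1,t_n}\oplus\theta_{0,1}.
\]
We compare $\phi_p$ and $\phi_q$ along any sequences $p\leq q$ tending to infinity. Choose $t<\min(t_p,t_q)$. By \eqref{eq:add}, replacing $t_p$ and $t_q$ by $t$ removes only negligible summands. Moreover,
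\[
 \chi_q^\pm-\chi_p^\pm\oplus\theta^{\oplus(q-p)}\longrightarrow0
\]
pointwise. The extra copies of $\theta$ combine to $(\theta^{\oplus(q-p)})_{0,2t}$, which is negligible. Thus $(\phi_n)$ is unitarily equivalent to its reparameterizations. By (S2), there are unitaries $u_n$ such that $u_n\phi_nu_n^*$ converges to a homomorphism $\mathcal E(\rho_+,\rho_-)$.

The same comparison shows that its $\au$-class does not depend on $(t_n)$ or on the order of the coordinates. The class is also unchanged on adding a standard pair $(\rho,\rho)$, whose contribution is negligible.

\emph{Homotopy invariance.} We use the shifting argument of \cite{Ph}. Consider a standard pair over $\mathrm C([0,1],B)$. For each $n$, evaluate $\chi_n^+$ along a partition of $[0,1]$. This gives maps $\chi^0,\ldots,\chi^d$, and we may assume that consecutive ones are within $1/n$ on the first $n$ test elements. Take $t=t_n$ small for their direct sum. The maps
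\[
 \chi^0_{1,t}\oplus\bigoplus_{l=1}^{d}\big(\chi^l_{-1,t}\oplus\chi^l_{1,t}\big)
 \qquad\text{and}\qquad
 \bigoplus_{l=0}^{d-1}\big(\chi^l_{1,t}\oplus\chi^l_{-1,t}\big)\oplus\chi^d_{1,t}
\]
are asymptotically equal, and both sums over $l$ are negligible by \eqref{eq:add}. The same holds for $\chi_n^-$. So the two endpoints have the same $\mathcal E$.

An arbitrary homotopy between standard pairs is made standard by Lemma~\ref{lem:absorb}. At each endpoint, this adds $(\Theta,\Theta)$ and conjugates by a unitary $U$ which commutes with $\Theta$ modulo compacts. The usual rotation joins $U\oplus U^*$ to $1$ through such unitaries. So these changes do not affect $\mathcal E$, and $\mathcal E$ depends only on the class $\kappa$.

\emph{The four properties.} By \eqref{eq:add}, $\phi_n$ is approximately a direct summand of $\theta_{0,1}$ plus a negligible sequence. It also has $\theta_{0,1}$ as a summand. Since $\gamma_{0,1}\sim\id$, this proves (i).

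For (ii), represent $[\phi]$ by the standard pair $(\Theta+r\phi r^*,\Theta)$, with $r\phi r^*$ in the first coordinate. Up to negligible summands, $\phi_n=\phi_{1,t_n}\oplus\theta_{0,1}$. Theorem~\ref{B}(i) gives $\theta_{0,1}\au\phi_{0,1}$. Since $\phi_{0,1}-\phi_{0,1-t_n}\to0$, the claim follows from \eqref{eq:add}.

For (iii), let $\Theta_{>n}$ be $\Theta$ with its first $n$ entries replaced by zero. The pair
\[
 \Big((\rho_+)_{1,t_n}\oplus(\rho_-)_{-1,t_n}\oplus\theta_{0,1},\quad
 (\Theta_{>n})_{1,t_n}\oplus(\Theta_{>n})_{-1,t_n}\oplus0\Big)
\]
has class $\kappa\otimes1$ for every $n$. Split its module into the head on which $\phi_n$ acts and a tail. The pair has the form $(\phi_n\oplus\tau_n,0\oplus\tau_n)$, up to compact errors tending to zero in norm. Identify the head with $B\otimes\VV$ by means of $u_n$. Together with $(\mathcal E(\kappa),0)$ at infinity, these pairs form a subordinate pair on the direct sum of $\mathrm C(\overline\N,B\otimes\VV)$ and the $c_0$-sum of the tails.

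For (iv), perform the construction over $\mathrm C(\overline\N,B)$. It commutes with evaluations. So $\mathcal E(\kappa')$ is a limit of maps approximately unitarily equivalent to $\mathcal E(\kappa)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Compose the maps of Theorem~\ref{B}(ii) with $i$ and $j$. Since $\gamma_{0,1}\sim\id$, this gives homomorphisms $\theta\sim\alpha\otimes\id$ and $\theta'\sim\beta\otimes\id$ between $A\otimes\VV$ and $B\otimes\VV$. As in \eqref{eq:inverse}, $\theta'\theta\sim\id$ and $\theta\theta'\sim\id$. We have $\VV\otimes\VV\cong\VV$ by \cite{GL}. So we may replace $A$ and $B$ by these stabilizations, with mutually inverse classes $\kappa\in\KK_\theta(A,B)$ and $\kappa'\in\KK_{\theta'}(B,A)$.

Put $\phi=\mathcal E(\kappa)$ and $\psi=\mathcal E(\kappa')$. By (i) and (iii) of Proposition~\ref{prop:E}, $\psi\phi\sim\id$ and
\[
 1=(\kappa'\otimes1)(\kappa\otimes1)\rightsquigarrow[\psi](\kappa\otimes1)\rightsquigarrow[\psi\phi].
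\]
Apply (ii) and (iv) with $\id_{A\otimes\VV}$ in place of $\theta$. They give $\psi\phi\otimes\id_\VV\au\id$. Likewise $\phi\psi\otimes\id_\VV\au\id$, and intertwining gives the isomorphism.

Conversely, an isomorphism is a bidual equivalence, and its own class is invertible.
\end{proof}

\section{Examples and consequences}\label{sec:ex}

\subsection{Injective summands}

The following Voiculescu-type lemma is standard.

\begin{lemma}\label{lem:voic}
Let $S$ be unital, simple and infinite dimensional, and let $\M$ be a properly infinite von Neumann algebra. Any two unital weakly nuclear homomorphisms $\phi,\psi:S\to\M$ satisfy $\phi\sw\psi$.
\end{lemma}
\begin{proof}
It suffices to show $\eta\mu\prec\phi$ for unital completely positive maps $\mu:S\to\mathrm M_n$ and $\eta:\mathrm M_n\to\M$. Fix a finite subset of $S$ containing $1$. Glimm's lemma, Kadison transitivity and excision of pure states give $c_1,\ldots,c_n\in S$ and a positive $h$ of norm one with
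\[
 hc_i^*ac_jh\approx\mu(a)_{ij}h^2
\]
on this set. A spectral projection of $\phi(h)$ near $1$ is full in $\M$, so it is the range of an isometry $s$. Write $\eta(e_{ij})=\sum_lb_{li}^*b_{lj}$, and take isometries $t_l\in\M$ with orthogonal ranges. Then $V=\sum_{i,l}\phi(c_ih)st_lb_{li}$ is nearly an isometry, and $V^*\phi V\approx\eta\mu$.
\end{proof}

\begin{example}[Known nuclear cases]
Let $A$ be unital, separable, simple, nuclear, monotracial and infinite dimensional. Any two unital homomorphisms from $A$ to a von Neumann algebra are equivalent. This follows from Lemma~\ref{lem:voic} on the properly infinite part and from \cite{Co} on the finite part. The bidual of $A$ is the sum of the hyperfinite $\mathrm{II}_1$ factor and a properly infinite algebra. So unital homomorphisms $A\to\Q^{**}$ and $\Q\to A^{**}$ exist, and any such pair is a bidual equivalence. We recover $A\otimes\WW\cong\WW$.

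In the same way, any two unital Kirchberg algebras are bidual equivalent. For them $\KK_\alpha=\KK$, and Theorem~\ref{C} is the $\VV$-stable form of the Kirchberg--Phillips theorem.
\end{example}

\begin{example}[Size of the invariant]\label{ex:sharp}
Continuity cannot be omitted: $\mathrm C([0,1])$ and $\mathrm C(\mathbb T)$ have isomorphic biduals. Nor can the bidual be replaced by its tracial summand. Dadarlat \cite{Da1} constructed simple monotracial nonnuclear subalgebras of $\Q$ with the ordered $\mathrm K$-theory of $\Q$. Their tracial closure is hyperfinite, but their stabilizations are not nuclear.
\end{example}

\subsection{Reduced free products}

Keep the notation of Theorem~\ref{D}, with $M\neq\C$, and let $\varphi$ be the state on $M$. Put $S_i=A_i\fr P$ and $L=M\fr P$, a reduced $\mathrm C^*$-algebraic free product. Then $S_i\subset L$, and $S_i$ is exact by \cite{Dy}. Call a representation of $A_i$ \emph{normal} if it extends normally to $M$.

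\begin{lemma}[The singular part]\label{lem:sing}
Let $C$ be $A_i$ or $M$, and let $\pi$ be a unital representation of $S=C\fr P$. Let $e\in\pi(C)''$ be the complement of the normal part of $\pi|_C$, and let $z$ be its central support in $\pi(S)''$. If $e\neq0$, then $\pi(S_i)z$ lies in a properly infinite injective von Neumann subalgebra of $\pi(S)''z$.
\end{lemma}
\begin{proof}
Choose positive contractions $h_\lambda\in C$ with $\varphi(h_\lambda)\to0$ and $\pi(h_\lambda)\to e$ strongly. On the free product Hilbert space, let $Q$ be the projection onto the words beginning with a $C$-letter. Then $\|h_\lambda(1-Q)\|=\varphi(h_\lambda^2)^{1/2}$. If a reduced word $x$ begins and ends with $P$-letters, then $QxQ=0$, and hence $\|h_\lambda xh_\lambda\|\to0$. With $\E_C$ the canonical expectation, it follows that
\[
 e\pi(x)e=\pi(\E_C(x))e\qquad(x\in S).
\]

Let $V$ be the span of $1$ and the reduced words ending in a $P$-letter. For $w,w'\in V$, the element $\E_C(w^*w')$ is their scalar GNS inner product. Choose an orthonormal sequence $(w_j)$ in $V\cap S_i$ whose span is dense in $V$ for the GNS norm. It is infinite. The operators $v_j=\pi(w_j)e$ satisfy
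\[
 v_j^*v_k=\delta_{jk}e,\qquad\sum_jv_jv_j^*=z,\qquad v_j^*\pi(S_i)v_k\subset\pi(A_i)e .
\]
So $\pi(S_i)z$ lies in a copy of $\pi(A_i)''e\mathbin{\bar\otimes}\mathcal B(\ell^2)$, which is injective.
\end{proof}

\begin{lemma}[The normal part]\label{lem:normal}
A unital representation $\pi$ of $S_i$ which is normal on $A_i$ extends uniquely to a homomorphism $L\to\pi(S_i)''$ which is normal on $M$.
\end{lemma}
\begin{proof}
By semidiscreteness and Kaplansky's theorem, $\id_M$ is a point-weak$^*$ limit of normal unital completely positive maps $\theta:M\to A_i$. After taking convex combinations, $\|\varphi\theta-\varphi\|\to0$.

We modify $\theta$ so that it preserves $\varphi$. Put $\omega=\varphi+(\varphi\theta-\varphi)_+$. Sakai's Radon--Nikodym theorem gives $0\leq c\leq1$ in $M$ with $\varphi=\omega(c\cdot c)$. Then $\varphi\theta(c\cdot c)\leq\varphi$ and $\varphi\theta(1-c^2)\to0$. Let $\rho$ be a state proportional to $\varphi-\varphi\theta(c\cdot c)$, and put
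\[
 \theta'(x)=\theta(cxc)+\rho(x)(1-\theta(c^2)).
\]
These maps are unital and completely positive, and they preserve $\varphi$. They tend to $\id_M$ point-weak$^*$, and hence point-strong$^*$ by the Schwarz inequality.

By \cite[Theorem~2.2]{BD}, there are contractions $\theta'*\id:L\to S_i$ acting letter by letter on reduced words. On the algebraic free product of $M$ and $P$, the maps $\pi\circ(\theta'*\id)$ converge strongly to the required extension. This extension is therefore contractive for the reduced norm.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}]
By the two lemmas, $S_i^{**}=X_i\oplus Y_i$, where $Y_i$ is injective and properly infinite (or zero), and $S_i\to X_i$ extends to a homomorphism $\lambda_i:L\to X_i$ which is normal on $M$. Uniqueness of the extension gives the following.
\begin{itemize}
\item[($*$)] If $\Pi$ is a unital representation of $L$ which is normal on $M$, then the normal extension of $\Pi|_{S_i}$ vanishes on $Y_i$ and carries $\lambda_i$ to $\Pi$.
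\end{itemize}
Define $\alpha:S_1\to X_2\oplus Y_2$ by $\lambda_2|_{S_1}$ in the first summand and by any unital homomorphism in the second. Define $\beta$ symmetrically. In $X_1$ we have $\bar\beta\alpha=\id$ by ($*$). In $Y_1$ we have $\bar\beta\alpha\sw\id$ by Lemma~\ref{lem:voic}. By symmetry, it remains only to prove that $\alpha$ is continuous.

Let $\pi:S_2^{**}\to\M$ be a unital homomorphism, which we may assume has weakly dense range. Split $\M$ into three central summands. The first is the support of $\pi(Y_2)$. The other two are the part $z$ of Lemma~\ref{lem:sing} for the representation $\Pi=\pi\lambda_2$ of $L$, and its complement in the support of $\pi(X_2)$. On the last summand $\Pi$ is normal on $M$, so $\pi\alpha=\pi'\alpha$ by ($*$).

The first two summands are properly infinite, and on them both $\pi\alpha$ and $\pi|_{S_2}$ are weakly nuclear. On the first, this holds because a homomorphism from an exact algebra to an injective von Neumann algebra is nuclear. On the second, it follows from Lemma~\ref{lem:sing}. Since $S_2$ is locally reflexive, the normal extension $\pi'$ of $\pi|_{S_2}$ is weakly nuclear there as well, and hence so is $\pi'\alpha$. Lemma~\ref{lem:voic} gives $\pi\alpha\sw\pi'\alpha$. Now apply Theorem~\ref{A}.
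\end{proof}

\begin{corollary}
Let $A_1,\ldots,A_n$ be unital separable nuclear algebras, with states $\varphi_i$ that are faithful on the GNS closures $A_i''$. The isomorphism class of
\[
 (A_1\fr\cdots\fr A_n\fr D)\otimes\WW
\]
depends only on the pairs $(A_i'',\varphi_i)$. If the states are traces, this algebra is isomorphic to $D\otimes\WW$. No UCT assumption is needed.
\end{corollary}
\begin{proof}
Since $D\cong D\fr D$, these free products are simple by Avitzour's criterion \cite{Av}. Apply Theorem~\ref{D} to one factor at a time.

In the tracial case, replace each $A_i$ by a weakly dense unital AF subalgebra of $A_i''$. By the main theorem of \cite{ELN}, the new product is isomorphic to $F\fr D$, where $F$ is simple, nuclear, monotracial and infinite dimensional. Theorem~\ref{D} replaces $F$ by the Jiang--Su algebra $\mathcal Z$, and $\mathcal Z\fr D\cong D$ by \cite{HP}.
\end{proof}

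\begin{thebibliography}{99}
\bibitem{Av} D. Avitzour, \emph{Free products of $\mathrm C^*$-algebras}, Trans. Amer. Math. Soc. 271 (1982).
\bibitem{BD} E. Blanchard and K. Dykema, \emph{Embeddings of reduced free products of operator algebras}, Pacific J. Math. 199 (2001).
\bibitem{BO} N. Brown and N. Ozawa, \emph{$\mathrm C^*$-algebras and finite-dimensional approximations}, Amer. Math. Soc., 2008.
\bibitem{CGNN} A. Ciuperca, T. Giordano, P. W. Ng and Z. Niu, \emph{Amenability and uniqueness}, Adv. Math. 240 (2013).
\bibitem{Co} A. Connes, \emph{Classification of injective factors}, Ann. of Math. 104 (1976).
\bibitem{Da1} M. Dadarlat, \emph{Nonnuclear subalgebras of AF algebras}, Amer. J. Math. 122 (2000).
\bibitem{Da2} M. Dadarlat, \emph{On the topology of the Kasparov groups and its applications}, J. Funct. Anal. 228 (2005).
\bibitem{Dy} K. Dykema, \emph{Exactness of reduced amalgamated free product $\mathrm C^*$-algebras}, Forum Math. 16 (2004).
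\bibitem{EGLN} G. A. Elliott, G. Gong, H. Lin and Z. Niu, \emph{The classification of simple separable $\KK$-contractible $\mathrm C^*$-algebras with finite nuclear dimension}, J. Geom. Phys. 158 (2020).
\bibitem{ELN} G. A. Elliott, C. G. Li and Z. Niu, \emph{Classification of reduced free products of nuclear $\mathrm C^*$-algebras}, arXiv:2610.36459.
\bibitem{Ga1} J. Gabe, \emph{A new proof of Kirchberg's $\mathcal O_2$-stable classification}, J. Reine Angew. Math. 761 (2020).
\bibitem{Ga2} J. Gabe, \emph{Classification of $\mathcal O_\infty$-stable $\mathrm C^*$-algebras}, Mem. Amer. Math. Soc. 293 (2024).
\bibitem{GL} G. Gong and H. Lin, \emph{On classification of non-unital amenable simple $\mathrm C^*$-algebras, II}, J. Geom. Phys. 158 (2020).
\bibitem{Ha1} U. Haagerup, \emph{A new proof of the equivalence of injectivity and hyperfiniteness for factors on a separable Hilbert space}, J. Funct. Anal. 62 (1985).
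\bibitem{Ha2} U. Haagerup, \emph{Quasitraces on exact $\mathrm C^*$-algebras are traces}, C. R. Math. Acad. Sci. Soc. R. Can. 36 (2014).
\bibitem{HT1} U. Haagerup and S. Thorbj{\o}rnsen, \emph{Random matrices and $\mathrm K$-theory for exact $\mathrm C^*$-algebras}, Doc. Math. 4 (1999).
\bibitem{HT2} U. Haagerup and S. Thorbj{\o}rnsen, \emph{A new application of random matrices: $\operatorname{Ext}(\mathrm C^*_{\mathrm{red}}(F_2))$ is not a group}, Ann. of Math. 162 (2005).
\bibitem{HP} I. Hirshberg and N. C. Phillips, \emph{An isomorphism theorem for infinite reduced free products}, arXiv:2602.10220.
\bibitem{Ja} B. Jacelon, \emph{A simple, monotracial, stably projectionless $\mathrm C^*$-algebra}, J. Lond. Math. Soc. 87 (2013).
\bibitem{Ka} G. Kasparov, \emph{Hilbert $\mathrm C^*$-modules: theorems of Stinespring and Voiculescu}, J. Operator Theory 4 (1980).
\bibitem{KR} E. Kirchberg and M. R{\o}rdam, \emph{Purely infinite $\mathrm C^*$-algebras: ideal-preserving zero homotopies}, Geom. Funct. Anal. 15 (2005).
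\bibitem{KiKu} A. Kishimoto and A. Kumjian, \emph{Simple stably projectionless $\mathrm C^*$-algebras arising as crossed products}, Canad. J. Math. 48 (1996).
\bibitem{Na} N. Nawata, \emph{Tensor products of the Razak--Jacelon algebra and reduced free group $\mathrm C^*$-algebras}, arXiv:2612.03081.
\bibitem{Ph} N. C. Phillips, \emph{A classification theorem for nuclear purely infinite simple $\mathrm C^*$-algebras}, Doc. Math. 5 (2000).
\bibitem{Ro} L. Robert, \emph{Classification of inductive limits of $1$-dimensional NCCW complexes}, Adv. Math. 231 (2012).
\bibitem{Sh} D. Shlyakhtenko, \emph{On the isomorphism of semicircular algebras: free complementation in free group factors}, arXiv:2610.19590.
\bibitem{Sk} G. Skandalis, \emph{Une notion de nucl\'earit\'e en $\mathrm K$-th\'eorie}, K-Theory 1 (1988).
\end{thebibliography}
\end{document}
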